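\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmsansnum}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\ab}{\mathfrak{a}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{The entropy deficit of convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be any discrete group of automorphisms of a properly convex open set $\Om$ of dimension $n$, and let $\delta$ be its critical exponent for the Hilbert metric. We prove that $n-1-\delta$ is comparable, with constants depending only on $n$, to the bottom of the spectrum of an explicit Schr\"odinger operator on $\Om/\Gamma$. The estimate becomes exact near hyperbolic structures. This characterizes the equality $\delta=n-1$ for all discrete groups. We deduce that, on a compact manifold with no hyperbolic structure, the entropies of the strictly convex projective structures are bounded away from $n-1$ in terms of the simplicial volume.
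\end{abstract}

\maketitle

\section{Introduction}

The growth of a discrete group of hyperbolic isometries can be read in the spectrum of its quotient. By work of Elstrodt, Patterson and Sullivan (see \cite{sullivan}), if the critical exponent $\delta$ is at least $(n-1)/2$, then the bottom of the spectrum of the Laplacian is $\delta(n-1-\delta)$. The purpose of this article is to find what replaces this formula when hyperbolic space is replaced by an arbitrary Hilbert geometry.

Let $\Om\subset\mathbb{P}^n(\R)$, $n\geq 2$, be a properly convex open set with Hilbert metric $d_\Om$. Let $\Gamma$ be a discrete group of projective transformations preserving $\Om$, and put $M=\Om/\Gamma$. The critical exponent is
$$\delta=\inf\Big\{s>0:\ \sum_{\gamma\in\Gamma}e^{-s\,d_\Om(o,\gamma o)}<\infty\Big\}.$$
When $M$ is a compact manifold and $\Om$ is strictly convex, $\delta$ is both the volume entropy of $\Om$ and the topological entropy $h_{top}$ of the geodesic flow. In this setting Crampon obtained the following result.

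\begin{thmsansnum}[\cite{crampon}]
A compact strictly convex projective $n$-manifold satisfies $h_{top}\leq n-1$, and equality holds exactly for hyperbolic structures.
\end{thmsansnum}

Both halves of this theorem have since been extended. Tholozan \cite{tholozan} proved the inequality for every $\Om$ by comparing $d_\Om$ with the metric of an affine sphere, and Vernicos and Walsh \cite{vw} gave another proof. Barthelm\'e, Marquis and Zimmer \cite{bmz}, building on \cite{tholozan} and on Ledrappier and Wang \cite{lw}, treated the equality for manifolds of finite volume. Zimmer \cite{zimmer} and recently Kim and Zimmer \cite{kz} treated it for classes of projective Anosov groups. These results do not estimate the deficit $n-1-\delta$, and those on the equality all require some finiteness of the group. We determine the deficit up to a dimensional constant, with no assumption on $\Om$ or $\Gamma$.

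The affine sphere over $\Om$ provides an invariant Riemannian metric $g$, the Blaschke metric, which is uniformly bi-Lipschitz to $d_\Om$. It also provides an invariant cubic form $A$, the Pick tensor, which vanishes identically only for ellipsoids (see section \ref{affine} for the normalizations). Set
$$\kappa=\frac{n^2-1}{n(n+3)},\qquad q(\ph)=\int_M |\nabla\ph|^2+\kappa|A|^2\ph^2,\qquad \lambda=\inf_{\ph}\frac{q(\ph)}{\int_M\ph^2},$$
where $\ph$ ranges over nonzero Lipschitz functions with compact support in $M$. We call these test functions. Thus $\lambda$ is the bottom of the spectrum of $-\Delta+\kappa|A|^2$ on $M$.

\begin{thm}\label{main}
Let $\Gamma$ be a discrete group of automorphisms of a properly convex open set $\Om\subset\mathbb{P}^n(\R)$.
\begin{enumerate}
\item There is a constant $C$, depending only on $n$, such that
$$C^{-1}\lambda\ \leq\ n-1-\delta\ \leq\ C\lambda.$$
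\item For every $\eta>0$ there is $\eps=\eps(n,\eta)>0$ such that, if $\sup|A|\leq\eps$ and $\delta\geq (n-1)/2$, then
$$(1-\eta)\lambda\ \leq\ \delta(n-1-\delta)\ \leq\ (1+\eta)\lambda.$$
\end{enumerate}
\end{thm}

If $M$ is compact, $\lambda$ vanishes exactly when $A$ does, so (1) contains Crampon's theorem. If $A=0$, then (2) is the Elstrodt--Patterson--Sullivan formula.

The equality case has a geometric description. Call $x\in\Om$ \emph{$\eps$-round} if, in some affine chart centered at $x$, the set $\Om$ lies between the euclidean balls of center $0$ and radii $1$ and $1+\eps'$, for some $\eps'<\eps$. These points form an invariant open set $\Om_\eps$, with quotient $M_\eps$.

\begin{cor}\label{corequality}
We have $\delta=n-1$ if and only if, for every $\eps>0$, there is a test function $\ph$ supported in $M_\eps$ with $\int_M|\nabla\ph|^2\leq\eps\int_M\ph^2$.

If $\Om$ is not an ellipsoid, then $\sum_{\gamma}e^{-(n-1)d_\Om(o,\gamma o)}<\infty$; if moreover $M$ has finite volume, then $\delta<n-1$.
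\end{cor}

The last assertion recovers the theorem of \cite{bmz}. In infinite volume the equality $\delta=n-1$ does not force $\Om$ to be an ellipsoid; see section \ref{folner}.

The second part of theorem \ref{main} gives the exact rate at which the entropy leaves its maximum.

\begin{cor}\label{corexpansion}
Consider a sequence of compact convex projective $n$-manifolds along which $\sup|A|\to0$ and the first nonzero eigenvalue of the Laplacian stays bounded away from $0$, for instance structures on a fixed manifold converging to a hyperbolic one. Then
$$n-1-\delta=\Big(\frac{n+1}{n(n+3)}+o(1)\Big)\frac{1}{\vol M}\int_M|A|^2.$$
\end{cor}

For surfaces, a closely related second order computation is that of the pressure metric on the Fuchsian locus, by Labourie and Wentworth \cite{labw}. An example in section \ref{constant} shows that this expansion does not extend to a global lower bound for the deficit with the same constant.

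Crampon also asked for the extreme values of the entropy on the deformation space. Nie \cite{nie} showed that the infimum can be $0$. The supremum is in question on manifolds that carry strictly convex structures but no hyperbolic one. Such manifolds exist exactly in dimensions $n\geq4$ \cite{benoistqi,kapovich}. We show that for them the supremum is strictly less than $n-1$. Write $\|M\|$ for the simplicial volume.

\begin{thm}\label{gap}
For $n\geq4$ and $V>0$ there is $\eps(n,V)>0$ with the following property. If a compact $n$-manifold $M$ with $\|M\|\leq V$ admits no hyperbolic structure, then every strictly convex projective structure on $M$ satisfies
$$h_{top}\leq n-1-\eps(n,V).$$
\end{thm}

The closest Riemannian statement, due to Chen, Rong and Xu \cite{crx}, needs a bound on the diameter, whereas the hypothesis here is topological. Our $\eps(n,V)$ is not effective. We do not decide whether it must depend on $V$, nor whether the supremum is attained.

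\medskip
The paper is organized as follows. Section \ref{prelim} collects facts on affine spheres, whose use in this problem goes back to \cite{tholozan}. Section \ref{smooth} contains the main computation: we replace $d_\Om$ by a smooth function whose Hessian is explicit, and derive a divergence identity in which $\kappa$ appears. Sections \ref{upper} and \ref{lower} integrate this identity in two ways, which gives the two sides of theorem \ref{main}. Section \ref{equality} deals with the equality case, and section \ref{nonhyp} with theorem \ref{gap}.

\section{Preliminaries: objects and notations}\label{prelim}

The letter $C$ denotes positive constants that depend only on $n$ and may change from line to line. Further dependence is shown by subscripts.

\subsection{Hilbert geometry}
Let $\Cone\subset\R^{n+1}$ be an open convex cone over $\Om$. We lift automorphisms of $\Om$ to linear maps of determinant $\pm1$ preserving $\Cone$. For $x,y\in\Cone$ put $\mu(x,y)=\inf\{c>0: cy-x\in\overline\Cone\}$. The Hilbert metric is given by
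\begin{equation}\label{birkhoff}
d_\Om([x],[y])=\tfrac12\log\big(\mu(x,y)\,\mu(y,x)\big).
\end{equation}

\subsection{The affine sphere}\label{affine}
The following facts are due to Calabi, Cheng and Yau \cite{calabi,cy1,cy2}, or are classical; see \cite{loftin,ns}. There is a unique hyperbolic affine sphere $H\subset\Cone$ with center $0$ and affine mean curvature $-1$ which is asymptotic to $\partial\Cone$. It is a real analytic, strictly convex hypersurface, and it meets each ray of $\Cone$ once. We identify it with $\Om$. The flat connection $\bar\nabla$ of $\R^{n+1}$ splits at $x\in H$ as
\begin{equation}\label{structure}
\bar\nabla_XY=\nabla_XY+A(X,Y)+g(X,Y)\,x,
\end{equation}
where $g$ is a complete Riemannian metric and $\nabla$ is its Levi-Civita connection. We write $A_X=A(X,\cdot)$ and $A(X,Y,Z)=g(A(X,Y),Z)$, and $|A|^2=\sum A_{ijk}^2$ in an orthonormal frame $(e_i)$. Then:
\begin{itemize}
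\item $A$ is totally symmetric and trace free, and $\nabla A$ is totally symmetric; hence $\dv A=0$;
\item $\det(x,e_1,\dots,e_n)=\pm1$;
\item $\mathrm{Ric}\geq-(n-1)g$;
\item $A$ vanishes identically if and only if $\Om$ is an ellipsoid.
\end{itemize}
The conormal $x^*$ is the linear form that equals $1$ at $x$ and vanishes on $T_xH$. It is positive on $\overline\Cone\setminus\{0\}$, and $\langle x^*,y\rangle\geq1$ for $y\in H$ by convexity.

The distance $d$, the balls $B(x,R)\subset\Om$, and all gradients and volumes are those of $g$. The group $\Gamma$ may have torsion. Objects on $M$ are then invariant objects on $\Om$, integrated over a fundamental domain. For $F$ invariant under the diagonal action, and nonnegative or integrable, we have
\begin{equation}\label{exchange}
\int_M\int_\Om F(x,y)\,dy\,dx=\int_M\int_\Om F(y,x)\,dy\,dx.
\end{equation}

\subsection{Compactness}
To \emph{normalize} $\Om$ at $x$ is to apply the linear map sending $x,e_1,\dots,e_n$ to the standard basis, and to view $\Om$ in the affine chart $x+T_xH=\R^n$. It is then a bounded convex neighborhood of $0$, defined up to $O(n)$. Benz\'ecri's cocompactness theorem and the continuous dependence of $H$ on $\Om$ give the following.

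\begin{thmsansnum}[\cite{benzecri}; \cite{bh}, section 3]
The normalized domains form a compact set of properly convex open sets for the Hausdorff topology. If properly convex open sets converge to a properly convex open set, their affine spheres converge smoothly on compact subsets.
\end{thmsansnum}

Consequently a normalized domain lies between the euclidean balls of radii $1/C$ and $C$, and $C^{-1}d\leq d_\Om\leq Cd$. Also $A$ and its covariant derivatives are bounded, and $g$ has bounded geometry, uniformly in $\Om$. In particular the volumes of balls of radius $R$ lie between two constants. We also use the Poincar\'e inequality \cite{buser}: if $B=B(x,R)$ and $\ph_B$ is the mean of $\ph$ on $B$, then
\begin{equation}\label{poincare}
\int_B(\ph-\ph_B)^2\leq C_R\int_B|\nabla\ph|^2.
\end{equation}

\subsection{Round points}

\begin{lemma}\label{round}
For a sequence of pointed domains $(\Om_k,x_k)$, the following are equivalent:
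\begin{itemize}
\item[(a)] $x_k$ is $\eps_k$-round for some $\eps_k\to0$;
\item[(b)] the domains $\Om_k$, normalized at $x_k$, converge to the unit ball;
\item[(c)] $\int_{B(x_k,1)}|A|^2\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
By continuity, (b) implies (a) and (c). Under (a), in the given charts the affine spheres converge to the standard hyperboloid. The normalizing maps can then be chosen to tend to the identity, which gives (b). Under (c), any limit of the normalized domains has $A=0$ on an open set, hence everywhere by analyticity. It is a normalized ellipsoid, that is the unit ball.
\end{proof}

Since the ball is homogeneous, it follows that for all $\eps,R>0$ there is $\eps'=\eps'(n,\eps,R)>0$ such that
\begin{equation}\label{spread}
x\in\Om_{\eps'}\ \text{ and }\ d(x,y)\leq R\quad\Longrightarrow\quad y\in\Om_\eps.
\end{equation}

\begin{lemma}\label{localization}
Every test function satisfies $\int_{M\setminus M_\eps}\ph^2\leq C_\eps\, q(\ph)$.
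\end{lemma}
\begin{proof}
Suppose that $B=B(y,1)$ is not contained in $\Om_\eps$. By \eqref{spread} and lemma \ref{round}, $\int_B|A|^2\geq 1/C_\eps$. Moreover
$$\ph_B^2\int_B|A|^2\leq2\int_B|A|^2\ph^2+C\int_B(\ph-\ph_B)^2.$$
With \eqref{poincare}, this gives
$$\int_{B\setminus\Om_\eps}\ph^2\leq C_\eps\int_B|\nabla\ph|^2+\kappa|A|^2\ph^2.$$
This inequality is trivial when $B\subset\Om_\eps$. Integrate it over $y\in M$ and use \eqref{exchange}.
\end{proof}

\section{A smooth Hilbert distance}\label{smooth}

\subsection{The function $\rho$}
Fix $o\in H$ and define
$$u(x)=\log\langle o^*,x\rangle,\qquad v(x)=\log\langle x^*,o\rangle,\qquad \rho=\frac{u+v}{2}\geq0,$$
$$N=\nabla\rho,\qquad T=\nabla\frac{u-v}{2},\qquad E=e^{-2\rho},\qquad Q=|A|^2+|T|^2.$$
On the hyperboloid, $u=v=\log\cosh d(o,\cdot)$ and $T=0$. We identify vectors with $1$-forms using $g$.

\begin{lemma}\label{identities}
We have $|N|^2=1-E+|T|^2$ and
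\begin{align*}
\nabla N&=g+A_T-N\otimes N-T\otimes T,\\
\nabla T&=A_N-N\otimes T-T\otimes N.
\end{align*}
\end{lemma}
\begin{proof}
Differentiating the relations that define $x^*$ gives $\langle \bar\nabla_Xx^*,x\rangle=0$ and $\langle \bar\nabla_Xx^*,Y\rangle=-g(X,Y)$. Differentiating again shows that the map $x\mapsto x^*$ satisfies \eqref{structure} with $A$ replaced by $-A$. Hence
$$\nabla^2u=g+A_{\nabla u}-du\otimes du,\qquad \nabla^2v=g-A_{\nabla v}-dv\otimes dv.$$
Take the half sum and the half difference, with $\nabla u=N+T$ and $\nabla v=N-T$.

Next, pairing with $x^*$ and with the $\bar\nabla_Xx^*$ shows that
\begin{equation}\label{decomposition}
o=e^{v}(x-\nabla v).
\end{equation}
Applying $o^*$ gives $1=e^{u+v}(1-g(\nabla u,\nabla v))$. So $|N|^2-|T|^2=g(\nabla u,\nabla v)=1-E$.
\end{proof}

\begin{lemma}\label{bounds}
We have $0\leq d_\Om(o,\cdot)-\rho\leq C$ and $|N|,Q\leq C$. For every $\eta>0$ there is $\eps=\eps(n,\eta)>0$ such that $Q\leq\eta$ on $\Om_\eps$, for every choice of $o$.
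\end{lemma}
\begin{proof}
Since $o^*\geq0$ on $\overline\Cone$, we have $\mu(x,o)\geq e^u$. Write $x=e^u(o+w)$ with $w\in T_oH$. Then $w$ lies in the domain normalized at $o$, so $o-w/C\in\Cone$. Thus $(1+C)o-(o+w)\in\Cone$, and $\mu(x,o)\leq(1+C)e^u$. Exchanging $x$ and $o$ and using \eqref{birkhoff} gives the first claim.

Now normalize at $x$. By \eqref{decomposition}, $-\nabla v\in\Om$. Since $o^*>0$ on $\Cone$, we have $1+g(\nabla u,w)>0$ for all $w\in\Om$. So $|\nabla u|,|\nabla v|\leq C$.

Finally, take a sequence as in lemma \ref{round}, with arbitrary points $o_k$. At $x_k$ we have $A\to0$, and the preceding argument gives $|\nabla u|,|\nabla v|\leq1+o(1)$. Hence
$$4|T|^2=|\nabla u|^2+|\nabla v|^2-2+2E\leq 2E+o(1).$$
If $d(o_k,x_k)\to\infty$, then $T\to0$. If $d(o_k,x_k)$ is bounded, then $T\to0$ by smooth convergence to the hyperboloid. Every subsequence has a further subsequence of one of these two types.
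\end{proof}

\subsection{A divergence identity}
For $s>0$ and a vector field $X$, put
$$\sigma=n-1-s,\qquad D_sX=e^{s\rho}\dv(e^{-s\rho}X)=\dv X-s\,g(N,X).$$
Lemma \ref{identities} gives
\begin{equation}\label{DN}
D_sN=\sigma-(s+2)|T|^2+(s+1)E.
\end{equation}
This relates the deficit to $|T|^2$, which depends on $o$. The next proposition replaces $|T|^2$ by the invariant quantity $|A|^2$.

\begin{prop}\label{corrector}
There is a vector field $Y$, given by a universal polynomial expression in $A,N,T$, such that $|Y|\leq CQ$ and
$$D_{n-1}Y=|A|^2-n(n+3)|T|^2+\mathcal R,\qquad |\mathcal R|\leq C\big(|T|\,Q^{3/2}+EQ\big).$$
\end{prop}
\begin{proof}
Put $a=g(N,T)$ and $b=A(N,N,T)$. Let $S_{ij}=A_{ikl}A_{jkl}-\frac12|A|^2g_{ij}$ be the stress-energy tensor of $A$. It is divergence free, because
$$\nabla_i(A_{ikl}A_{jkl})=A_{ikl}\nabla_jA_{ikl}=\tfrac12\nabla_j|A|^2.$$
Write $D=D_{n-1}$. From lemma \ref{identities} and $\dv A=0$, $\tr A_X=0$, we get
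\begin{align*}
D(|T|^2N)&=|T|^2\big(nE-(n+1)|T|^2\big)+2b-2|N|^2|T|^2-2a^2,\\
D(aT)&=b-(n+3)a^2+A(T,T,T)+(1-|N|^2)|T|^2-|T|^4,\\
D(A(N,T))&=|A_N|^2-(n+2)b+|A_T|^2-A(T,T,T),\\
D(SN)&=\tr S-nS(N,N)+\langle S,A_T\rangle-S(T,T).
\end{align*}
Here $\tr S=(1-\frac n2)|A|^2$ and $S(N,N)=|A_N|^2-\frac12|A|^2|N|^2$, while $|N|^2-1=|T|^2-E$. So, modulo terms bounded by $C(|T|Q^{3/2}+EQ)$, the four right-hand sides are
$$2b-2|T|^2-2a^2,\qquad b-(n+3)a^2,\qquad |A_N|^2-(n+2)b,\qquad |A|^2-n|A_N|^2.$$
The terms in $a^2$, $b$ and $|A_N|^2$ cancel for
$$Y=\frac{n(n+3)}{2}|T|^2N-n\,aT+n\,A(N,T)+SN.\qedhere$$
\end{proof}

For $t>0$ let $Z=sN-tY$. We have $D_sY=D_{n-1}Y+\sigma g(N,Y)$ and $s(s+2)=n^2-1-\sigma(n+1+s)$. With \eqref{DN}, this yields the identity on which theorem \ref{main} rests:
\begin{equation}\label{key}
D_sZ=\sigma m-t|A|^2-(n^2-1)\Big(1-\frac t\kappa\Big)|T|^2+s(s+1)E-t\mathcal R,
\end{equation}
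where
$$m=s+(n+1+s)|T|^2-t\,g(N,Y).$$

\section{The upper bound for the entropy}\label{upper}

\subsection{Weighted growth}
Let $\Psi$ be a smooth function on $\Om$ with bounded gradient, and put
$$s(\Psi)=\inf\Big\{s>0:\int_\Om e^{\Psi-s\rho}<\infty\Big\}.$$
This is finite, since volumes grow at most exponentially. If $\Psi$ is $\Gamma$-invariant, then $\delta\leq s(\Psi)$: it suffices to integrate over the balls $B(\gamma o,1)$, which have bounded overlap. The next lemma uses exponential weights in the manner of Agmon \cite{agmon}.

\begin{lemma}\label{agmon}
Suppose $s=s(\Psi)>0$. There is no bounded smooth vector field $X$ such that $D_sX+g(\nabla\Psi,X)\leq-c<0$ outside a compact set.
\end{lemma}
\begin{proof}
Suppose that $X$ satisfies this outside a compact set $K$. Choose $0<\eps<s$ with $\eps|X||N|\leq c/2$, and let
$$w_R=\exp\big(\Psi-s\rho+\eps\min(\rho,2R-\rho)\big).$$
This function is integrable and locally Lipschitz, and $\dv(w_RX)\leq-\frac c2w_R$ almost everywhere outside $K$. Integrate against cutoff functions $\chi(\rho/j)$, whose gradients are $O(1/j)$, and let $j\to\infty$. We obtain
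$$\frac c2\int_{\Om\setminus K}w_R\leq\int_K|\dv(w_RX)|.$$
The right-hand side is independent of $R$ for large $R$. Letting $R\to\infty$ shows that $e^{\Psi-(s-\eps)\rho}$ is integrable, a contradiction.
\end{proof}

\subsection{The ground state as a weight}
There is a positive $\Gamma$-invariant function $\phi$ on $\Om$ with
$$-\Delta\phi+\kappa|A|^2\phi=\lambda\phi.$$
If $M$ is compact, it is the first eigenfunction. Otherwise, as in \cite{sullivan}, take the first Dirichlet eigenfunctions of an exhaustion of $M$, normalize their lifts at $o$, and pass to the limit using Harnack's inequality. By bounded geometry and interior estimates, $\nabla\log\phi$ is bounded. The existence of $\phi$ also shows that $\lambda$ is at most the first Dirichlet eigenvalue of the operator on a unit ball of $\Om$. Hence $\lambda\leq C$.

Let $0<\alpha<1$ and $0<t\leq\kappa$. Put $\Psi=\alpha\log\phi$ and $X=Z+\nabla\Psi$. The terms in $g(N,\nabla\Psi)$ cancel, and
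\begin{align*}
D_sX+g(\nabla\Psi,X)&=D_sZ+\alpha(\kappa|A|^2-\lambda)-\frac{1-\alpha}{\alpha}|\nabla\Psi|^2-t\,g(Y,\nabla\Psi)\\
&\leq D_sZ+\alpha(\kappa|A|^2-\lambda)+\frac{t^2|Y|^2}{1-\alpha}.
\end{align*}
By \eqref{key} we get
\begin{equation}\label{upperineq}
D_sX+g(\nabla\Psi,X)\leq\sigma m-\alpha\lambda+G+(s^2+s+C)E,
\end{equation}
where, for a fixed constant $C_0=C_0(n)$,
$$G=-(t-\alpha\kappa)|A|^2-(n^2-1)\Big(1-\frac t\kappa\Big)|T|^2+C_0t|T|Q^{3/2}+\frac{C_0t^2Q^2}{1-\alpha}.$$

\begin{prop}\label{propupper}
Suppose that $G\leq0$ and $t|g(N,Y)|\leq\frac12$ on $\Om$, and that $s=s(\Psi)>0$. Then $\delta\leq s\leq n-1$ and
$$\alpha\lambda\leq(n-1-s)(s+C\sup Q).$$
\end{prop}
\begin{proof}
Since $E\to0$ at infinity, lemma \ref{agmon} and \eqref{upperineq} imply $\sup(\sigma m)\geq\alpha\lambda\geq0$. If $\sigma<0$, then $s>1$ and $m\geq\frac12$, which is impossible. So $\sigma\geq0$, and then $m\leq s+CQ$.
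\end{proof}

\subsection{Choice of the parameters}\label{parameters}
We now prove the left-hand inequalities of theorem \ref{main}.

For (1), take $t\leq\kappa/2$ and $\alpha=t/(2\kappa)$. Since $Q$ is bounded, $C_0t|T|Q^{3/2}\leq\frac12|T|^2+Ct^2Q$. Since $n^2-1\geq3$, it follows that
\begin{equation}\label{Gneg}
G\leq-\frac t2|A|^2-|T|^2+Ct^2Q\leq-\frac t4Q
\end{equation}
once $t=t(n)$ is small enough. We also require $t|g(N,Y)|\leq\frac12$. If $s(\Psi)>0$, proposition \ref{propupper} gives $\lambda\leq C(n-1-\delta)$. If $s(\Psi)=0$, then $\delta=0$, and the same bound follows from $\lambda\leq C$.

For (2), let $0<\eta\leq\frac14$, and take $t=(1-\eta)\kappa$ and $\alpha=1-2\eta$. Then $G\leq-\eta\kappa Q+CQ^2/\eta$. By lemmas \ref{round} and \ref{bounds}, $\sup Q$ is as small as we like when $\sup|A|$ is small. So proposition \ref{propupper} applies, with $C\sup Q\leq\eta$. The function $s\mapsto(s+\eta)(n-1-s)$ decreases for $s\geq(n-1)/2$, and $\delta\geq\frac12$. Therefore
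$$(1-2\eta)\lambda\leq(\delta+\eta)(n-1-\delta)\leq(1+2\eta)\,\delta(n-1-\delta).$$
Since $\eta$ is arbitrary, this is the required inequality.

\section{The lower bound for the entropy}\label{lower}

\subsection{Averaging over an orbit}

\begin{prop}\label{proplower}
For $0<\eta\leq\frac14$ there is $\eps=\eps(n,\eta)>0$ such that, for every $s\in[\frac12,n-1]$ with $s>\delta$ and every test function $\ph$,
$$(s-\eta)(n-1-s)\int_M\ph^2\leq(1+2\eta)\,q(\ph)+C_\eta\int_{M\setminus M_\eps}\ph^2.$$
\end{prop}
\begin{proof}
Take $t=(1+\eta)\kappa$ and $\beta=1/(1+2\eta)$, and put
$$F=D_sZ-\frac{t^2|Y|^2}{4(1-\beta)}.$$
By \eqref{key},
$$F\geq\sigma(s-CQ)-(1+\eta)\kappa|A|^2+\eta(n^2-1)|T|^2+\Big(\frac34-CQ\Big)E-\frac{CQ^2}{\eta}.$$
By lemma \ref{bounds}, we can choose $\eps$ so that $CQ\leq\eta^2\kappa$ on $\Om_\eps$, for every base point $o$. Outside $\Om_\eps$ we only use that $Q$ is bounded. As $\kappa<1$, we obtain, for every $o$,
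\begin{equation}\label{Fbound}
F\geq\sigma(s-\eta)-(1+2\eta)\kappa|A|^2-C_\eta\mathbf 1_{\Om\setminus\Om_\eps}.
\end{equation}

A subscript $\gamma$ will indicate that the base point is $\gamma o$. Since $s>\delta$, the series $P=\sum_\gamma e^{-s\rho_\gamma}$ converges locally uniformly. For a quantity $f$ depending on the base point, set
$$\overline f=P^{-1}\sum_\gamma e^{-s\rho_\gamma}f_\gamma.$$
The vector field $U=\overline Z$ is $\Gamma$-invariant. The fields $N,Y$ and their covariant derivatives are bounded, so we may differentiate term by term. We get $-\nabla\log P=s\overline N=U+t\overline Y$, and
$$\dv U=\overline{D_sZ}+|U|^2+t\,g(\overline Y,U).$$
Completing the square and using $|\overline Y|^2\leq\overline{|Y|^2}$ gives $\dv U-\beta|U|^2\geq\overline F$. Finally,
$$0\leq\int_M|\nabla\ph+\beta\ph U|^2=\int_M|\nabla\ph|^2-\beta\int_M\ph^2\big(\dv U-\beta|U|^2\big).$$
Thus $\int_M\ph^2\overline F\leq(1+2\eta)\int_M|\nabla\ph|^2$, and $\overline F$ satisfies \eqref{Fbound}.
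\end{proof}

\begin{proof}[End of the proof of theorem \ref{main}]
We may assume $\delta<n-1$. For (1), take $\eta=\frac14$. Proposition \ref{proplower} and lemma \ref{localization} give $n-1-s\leq C\lambda$. Let $s$ decrease to $\max(\delta,\frac12)$, and note that $n-1-\max(\delta,\frac12)\geq\frac12(n-1-\delta)$.

For (2), lemma \ref{round} shows that $M_\eps=M$ when $\sup|A|$ is small enough. Letting $s$ decrease to $\delta\geq\frac12$, we get
$$(1-2\eta)\,\delta(n-1-\delta)\leq(\delta-\eta)(n-1-\delta)\leq(1+2\eta)\lambda.\qedhere$$
\end{proof}

\subsection{The constant}\label{constant}

\begin{proof}[Proof of corollary \ref{corexpansion}]
In this proof, integrals are taken for the normalized volume. Put $W=\kappa|A|^2$. Constant test functions give $\lambda\leq\int W$. Conversely, write $\ph=c+\psi$ with $\int\psi=0$, let $\lambda_1$ be the first nonzero eigenvalue of the Laplacian, and fix $0<\eta<1$. Since $\ph^2\geq(1-\eta)c^2-\psi^2/\eta$,
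$$q(\ph)\geq(1-\eta)c^2\int W+\Big(\lambda_1-\frac{\sup W}{\eta}\Big)\int\psi^2\geq(1-\eta)\int W\int\ph^2$$
far enough along the sequence. So $\lambda=(1+o(1))\int W\to0$. By theorem \ref{main}, $\delta\to n-1$ and $(n-1)(n-1-\delta)=(1+o(1))\lambda$.
\end{proof}

One might hope that $(n-1)(n-1-\delta)\geq\lambda$ always holds. It does not. Let $\Cone\subset\R^4\times\R^4$ be the product of two round cones, so that $n=7$. It is divided by $\Gamma_0\times\Gamma_0\times\mathbb Z$, where $\Gamma_0$ is a uniform lattice of the hyperboloid $\mathbb H^3$. Up to scale, $H$ consists of the points $(e^\theta x_1,e^{-\theta}x_2)$ with $x_i\in\mathbb H^3$. Formula \eqref{structure} gives $g=d\theta^2+\frac12(g_1+g_2)$. In an adapted orthonormal frame, the nonzero components of $A$ are $A_{\theta ii}=\pm1$, $1\leq i\leq6$, and their permutations. Thus $|A|^2=18$ and $\lambda=18\kappa=432/35$.

Let $d_1,d_2$ be the distances to base points in the two factors. By \eqref{birkhoff}, the Hilbert distance to the base point is at least $\max(d_1,d_2,|\theta|)$, with equality when $\theta=0$. So $\delta=4$, and $(n-1)(n-1-\delta)=12<\lambda$. In particular the smallness of $A$ cannot be removed from theorem \ref{main}(2).

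\section{Round points and the equality case}\label{equality}

The three subsections below prove the three assertions of corollary \ref{corequality}.

\subsection{The criterion}\label{folner}

\begin{lemma}\label{cutoff}
For every $\eps>0$, if $\lambda$ is small enough in terms of $n$ and $\eps$, there is a test function $\ph$ supported in $M_\eps$ with $\int_M|\nabla\ph|^2\leq\eps\int_M\ph^2$.
\end{lemma}
\begin{proof}
Take $\eps'$ from \eqref{spread} with $R=2$, and let $\chi=\max(0,1-d(\cdot,\Om_{\eps'}))$. If $\int_M\psi^2=1$, lemma \ref{localization} gives
$$\int_M(\chi\psi)^2\geq1-C_{\eps'}q(\psi),\qquad\int_M|\nabla(\chi\psi)|^2\leq(2+2C_{\eps'})\,q(\psi).$$
Take $\ph=\chi\psi$ with $q(\psi)$ small.
\end{proof}

By theorem \ref{main}, $\delta=n-1$ is equivalent to $\lambda=0$. So the lemma gives one implication of the criterion. The other holds because $\sup_{\Om_\eps}|A|\to0$ as $\eps\to0$.

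Here is an example. Cut a closed hyperbolic surface along a nonseparating simple closed geodesic, and glue copies of the result, indexed by $\mathbb N$, in a chain. The interior of the universal cover is a convex subset $\Om$ of the Klein disc, and it is not an ellipse. Points far along the chain are $\eps$-round, and there $g$ is uniformly comparable to the hyperbolic metric. Tent functions on the blocks $k,\dots,3k$ have Rayleigh quotients $O(k^{-2})$. Hence $\delta=1=n-1$.

\subsection{Convergence of the Poincar\'e series}
Lemma \ref{agmon}, with $\Psi=0$ and $X=N$, and formula \eqref{DN} show that $e^{-s\rho}$ is integrable for $s>n-1$. This is the bound of \cite{tholozan}. Let $n-1<s\leq n$ and take $t$ as in \eqref{Gneg}. Then $\sigma m\leq0$, and \eqref{key} gives $D_sZ\leq-\frac t4Q+CE$. Since $Z$ and $D_sZ$ are bounded, $\int_\Om e^{-s\rho}D_sZ=0$. Letting $s$ decrease to $n-1$, we obtain for every $\Om$
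$$\int_\Om|A|^2e^{-(n-1)\rho}\leq C\int_\Om e^{-(n+1)\rho}<\infty.$$
If $\Om$ is not an ellipsoid, $|A|$ is bounded below on some ball. Summing over the translates of this ball shows that the Poincar\'e series converges at $n-1$.

\subsection{The thin part}
For $x\in H$, consider the euclidean structure on $\R^{n+1}$ for which $x,e_1,\dots,e_n$ is orthonormal. Let $\|\cdot\|_x$ be the associated Hilbert--Schmidt norm on matrices. By compactness,
\begin{equation}\label{norms}
C_R^{-1}\|\cdot\|_x\leq\|\cdot\|_y\leq C_R\|\cdot\|_x\qquad\text{if }d(x,y)\leq R.
\end{equation}
The function $r(x)=\min_{\gamma\in\Gamma\setminus\{1\}}\|\gamma-1\|_x$ is positive and $\Gamma$-invariant. It is infinite if $\Gamma$ is trivial.

\begin{prop}\label{thick}
There is $r_0=r_0(n)>0$ such that, for every $\eps>0$, if $\lambda$ is small enough in terms of $n$ and $\eps$, then some $x\in\Om_\eps$ has $r(x)\geq r_0$.
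\end{prop}

The idea, that $\log r$ increases on average where $r$ is small, comes from Kazhdan and Margulis \cite{km}; see also \cite{glm}. We first work in hyperbolic space.

\begin{lemma}\label{abelian}
Let $H$ be the hyperboloid. For a nonzero abelian subalgebra $\ab\subset\mathfrak{so}(n,1)$, put
$$F_\ab(y)=\min\{\log\|X\|_y:\ X\in\ab,\ \|X\|_o=1\}.$$
There is $R=R(n)$ such that $\int_{B(o,R)}F_\ab\geq2$ for all $\ab$.
\end{lemma}
\begin{proof}
Let $y$ be at distance $t$ from $o$ in the direction $\xi\in S^{n-1}$. Decompose $X=X_-+X_0+X_+$ into weight spaces for the translations along this geodesic. Then
$$\|X\|_y^2=e^{2t}\|X_-\|_o^2+\|X_0\|_o^2+e^{-2t}\|X_+\|_o^2,$$
and $X_-=0$ exactly when the vector field induced by $X$ on $S^{n-1}$ vanishes at $\xi$. Let $p(\ab,\xi)$ be the minimum of $\|X_-\|_o$ over unit vectors of $\ab$. This function is continuous, and
$$F_\ab(y)\geq\max\big(-t,\ t+\log p(\ab,\xi)\big).$$

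We claim that $p(\ab,\xi)>0$ for almost every $\xi$. The zero set of each nonzero $X\in\ab$ has measure zero. If $X$ is not elliptic, it has one or two zeros, and by commutativity these are zeros of all of $\ab$. If $X$ is elliptic, its zeros are the isotropic lines in $\ker X$. The elliptic elements of $\ab$ are simultaneously diagonalizable over $\mathbb C$, so only finitely many kernels occur. This proves the claim.

The set of all $\ab$ is compact. Hence there is $c>0$ such that, for every $\ab$, we have $p(\ab,\cdot)\geq c$ on at least three quarters of the sphere. The mean of $F_\ab$ on the sphere of radius $t$ is then at least $\frac t2+\frac34\log c$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of proposition \ref{thick}]
We first show that there are $\eps_1,r_0>0$, depending only on $n$, such that
\begin{equation}\label{drift}
\int_{B(x,R)}\log\frac{r(y)}{r(x)}\,dy\geq1\qquad\text{if }x\in\Om_{\eps_1}\text{ and }r(x)<r_0.
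\end{equation}
Otherwise there are counterexamples $(\Om_k,\Gamma_k)$, normalized at a common point $o$, such that $\Om_k$ tends to the ball and $r_k=r(o)\to0$. With $C_R$ as in \eqref{norms}, let
$$\mathcal S_k=\big\{(\gamma-1)/r_k:\ \gamma\in\Gamma_k\setminus\{1\},\ \|\gamma-1\|_o\leq C_R^2r_k\big\}.$$
Along a subsequence, these sets converge to a nonempty compact set $\mathcal S$ of matrices of norm at least $1$.

If $(\gamma_k-1)/r_k\to X$, then $\gamma_k^{\lfloor t/r_k\rfloor}\to e^{tX}$ for all real $t$. So $e^{tX}$ is unimodular and preserves the round cone, and $X\in\mathfrak{so}(n,1)$. The commutator of two of the elements $\gamma$ defining $\mathcal S_k$ is within $O(r_k^2)$ of $1$, hence trivial for large $k$. Thus $\mathcal S$ spans an abelian subalgebra $\ab$.

For $y\in B(o,R)$, the minimum defining $r(y)$ is attained at one of the elements defining $\mathcal S_k$, by \eqref{norms}. Hence $\liminf\log(r(y)/r_k)\geq F_\ab(y)$. These functions are uniformly bounded, so Fatou's lemma and lemma \ref{abelian} give a contradiction. This proves \eqref{drift}.

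We may assume that $\eps\leq\eps_1$ is as small as we wish. Suppose that $r<r_0$ on $\Om_\eps$, and take $\ph$ from lemma \ref{cutoff}. By \eqref{drift} and \eqref{exchange},
$$\int_M\ph^2\leq\frac12\int_M\int_{B(x,R)}\log\frac{r(y)}{r(x)}\,\big(\ph(x)^2-\ph(y)^2\big)\,dy\,dx.$$
The logarithm is bounded by \eqref{norms}. Integrating \eqref{poincare} over all balls of radius $R+1$ gives
$$\int_M\int_{B(x,R)}(\ph(x)-\ph(y))^2\,dy\,dx\leq C\int_M|\nabla\ph|^2.$$
By the Cauchy--Schwarz inequality, $\int_M\ph^2\leq C\sqrt\eps\int_M\ph^2$. This is absurd for small $\eps$.
\end{proof}

Now suppose that $M$ has finite volume. If $r(x)\geq r_0$, the elements $\gamma$ with $d(x,\gamma x)\leq2$ satisfy $\|\gamma^{\pm1}\|_x\leq C$ by \eqref{norms}. They are therefore $r_0/C$-separated, and there are at most $C$ of them. So the image of $B(x,1)$ in $M$ has volume at least $1/C$. It follows that $\{r\geq r_0\}$ is bounded in $M$. If $\delta=n-1$, then $\lambda=0$, and this bounded set meets every $M_\eps$. By \eqref{spread}, the point $o$ is $\eps$-round for all $\eps$, and by lemma \ref{round}, $\Om$ is an ellipsoid. This completes the proof of corollary \ref{corequality}.

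\section{Manifolds without hyperbolic structure}\label{nonhyp}

\subsection{The round part of a simplex}
Tamburelli \cite{tamburelli} has recently bounded the volumes of simplices in an irreducible divisible convex set, by a constant that depends on the set. We need a constant that depends only on $n$, and we get one by counting only round points.

\begin{prop}\label{simplex}
There is $\eps_0=\eps_0(n)>0$ such that $\vol(\Sigma\cap\Om_{\eps_0})\leq C$ for every $\Om$ and every projective simplex $\Sigma$ spanned by $n+1$ points of $\Om$. Consequently, if $M$ is a compact manifold, then $\vol(M_{\eps_0})\leq C\|M\|$.
\end{prop}
\begin{proof}
Consider a line meeting $\Om$, with endpoints represented by $p_\pm\in\partial\Cone$, and let $\Pi$ be the plane they span. Put $z_t=e^tp_++e^{-t}p_-$. Then $x_t=[z_t]$ has unit speed for $d_\Om$. Define norms on $\R^{n+1}$ by
$$|w|_t=\inf\{c>0:\ cz_t\pm w\in\overline\Cone\},$$
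and let $\nu_t(w)$ be the distance from $w$ to $\Pi$ for $|\cdot|_t$. Since $e^{|h|}z_{t+h}-z_t\in\overline\Cone$, we have $\nu_{t+h}\leq e^{|h|}\nu_t$. Choose linear forms $\ell_\pm\geq0$ on $\Cone$ with $\ell_\pm(p_\pm)=0$ and $\ell_\pm(p_\mp)=1$. For $w\in\Cone$ we have $|w|_t\geq e^{\pm t}\ell_\pm(w)$. Thus
$$\theta_w(t):=\frac{\nu_t(w)}{|w|_t}\ \leq\ \theta_w^\pm(t):=\frac{\nu_t(w)}{e^{\pm t}\ell_\pm(w)}.$$
The function $\theta^+_w$ is nonincreasing and $\theta_w^-$ is nondecreasing.

There is $\eps_2=\eps_2(n)>0$ such that, when $x_t$ is $\eps_2$-round,
$$\nu_{t\pm1}\leq2\nu_t,\qquad\text{and}\qquad|w|_t\leq3\max_\pm e^{\pm t}\ell_\pm(w)\quad\text{for }w\in\Cone.$$
Indeed, for the round cone the first inequality holds with constant $1$, because translations along the line act trivially on $\R^{n+1}/\Pi$. The second holds with constant $2$: we may take $t=0$, $z_0=(1,0,\dots,0)$ and $\ell_\pm(w)=w_0\mp w_1$, and then $|w|_0\leq2w_0$. The general case follows from lemma \ref{round} by continuity.

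At such a time $t$ we therefore have
$$\min(\theta_w^+(t),\theta_w^-(t))\leq3,\qquad\theta_w^\pm(t\pm1)\leq\tfrac2e\,\theta_w^\pm(t).$$
Let $J$ be a maximal $1$-separated set of these times. Along the $t\in J$ with $\theta_w^+(t)\leq3$, taken in increasing order, $\theta^+_w$ decays geometrically with ratio $2/e$. The same holds for $\theta_w^-$ in decreasing order. Hence
\begin{equation}\label{sumtheta}
\sum_{t\in J}\theta_w(t)\leq\frac{6}{1-2/e}.
\end{equation}

Now let $\Sigma$ be nondegenerate, and let $x\in\Sigma\cap\Om_{\eps_0}$ with $\eps_0\leq\frac1{100}$. In a chart witnessing the roundness of $x$, the origin is a convex combination of the vertices. So either $x$ is a vertex, or two distinct vertices have nonpositive scalar product, and then their midpoint has norm less than $\frac34$. Thus $x$ is at bounded distance from a point of an edge. By \eqref{spread}, that point is $\eps_2$-round if $\eps_0$ is small. So $\Sigma\cap\Om_{\eps_0}$ is covered by the balls $B(x_t,R')$, where $R'=R'(n)$, the line runs over the edges of $\Sigma$, and $t\in J$.

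Normalize at $x_t$. The norm $|\cdot|_t$ is then, up to scale, uniformly equivalent to the euclidean norm. So a vertex $[w]$ lies within euclidean distance $C\theta_w(t)$ of the line. By convexity, $\Sigma$ lies within distance $C\max_w\theta_w(t)$ of the line. The density of the volume is bounded on $B(x_t,R')$ by compactness. Since $n\geq2$ and $\theta_w\leq1$, we get
$$\vol(\Sigma\cap B(x_t,R'))\leq C\sum_w\theta_w(t).$$
With \eqref{sumtheta}, this proves the first assertion.

The second follows by the straightening argument of Gromov and Thurston \cite{gromov}. We may pass to the orientation cover. Replace each singular simplex whose lift has vertices $w_i\in H$ by the simplex $(a_i)\mapsto[\sum a_iw_i]$. This operation is equivariant and preserves homology classes. If $0\leq\chi\leq1$ is smooth and supported in $M_{\eps_0}$, the form $\chi\,d\vol$ has integral at most $C$ in absolute value on each straight simplex. Evaluating on fundamental cycles gives $\int_M\chi\leq C\|M\|$.
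\end{proof}

\subsection{Proof of theorem \ref{gap}}
Let $M_k=\Om_k/\Gamma_k$ be compact strictly convex projective manifolds with $\|M_k\|\leq V$ and entropies tending to $n-1$. It is enough to show that some $M_k$ is diffeomorphic to a hyperbolic manifold.

By theorem \ref{main} and proposition \ref{thick}, we can normalize at a point $o$ in such a way that $\Om_k$ tends to the ball and $\|\gamma-1\|_o\geq r_0$ for all $\gamma\in\Gamma_k\setminus\{1\}$. Along a subsequence, the $\Gamma_k$ converge as closed sets to a discrete subgroup $\Gamma_\infty\subset O(n,1)$. By uniform discreteness, any relation between elements of $\Gamma_\infty$ holds between their approximants in $\Gamma_k$ for large $k$. In particular $\Gamma_\infty$ is torsion free. The Blaschke metrics converge smoothly, so $(M_k,o)$ converges in the pointed smooth topology to the hyperbolic manifold $M_\infty=\mathbb H^n/\Gamma_\infty$. A ball of fixed radius about $o$ consists of $\eps_0$-round points for large $k$. Hence $\vol(M_\infty)\leq CV$ by proposition \ref{simplex}.

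Suppose that $M_\infty$ is not compact. Then it has a cusp, so $\Gamma_\infty$ contains commuting unipotent elements $a_1,\dots,a_{n-1}$ with linearly independent logarithms. For large $k$, their approximants $a_{i,k}\in\Gamma_k$ commute, have eigenvalues close to $1$, and have linearly independent principal logarithms. By Benoist \cite{benoist}, $\Gamma_k$ is Gromov-hyperbolic and its nontrivial elements are biproximal: the eigenvalues of largest and smallest modulus are unique, simple and real. So the $a_{i,k}$ are powers of a single element $\gamma$, which has at most $\lfloor(n-1)/2\rfloor$ pairs of nonreal eigenvalues.

Write $\gamma=\gamma_e\gamma_h\gamma_u$ for the decomposition into commuting elliptic, hyperbolic and unipotent parts. For each pair of nonreal eigenvalues, let $I_j$ be the real matrix that acts by $\pm\sqrt{-1}$ on the two generalized eigenspaces of the pair, and by $0$ on the others. The principal logarithm of any power of $\gamma$ with eigenvalues close to $1$ lies in the span of $\log(\gamma_h\gamma_u)$ and the $I_j$. Therefore
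$$n-1\leq1+\Big\lfloor\frac{n-1}{2}\Big\rfloor,$$
which is false for $n\geq4$. Thus $M_\infty$ is compact, and $M_k$ is diffeomorphic to $M_\infty$ for large $k$. \qed

\begin{thebibliography}{99}

\bibitem{agmon} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem{bmz} T. Barthelm\'e, L. Marquis, A. Zimmer, Entropy rigidity of Hilbert and Riemannian metrics, \emph{Int. Math. Res. Not.} (2017); arXiv:1508.07474.

\bibitem{benoist} Y. Benoist, Convexes divisibles I, in \emph{Algebraic groups and arithmetic}, Tata Inst. Fund. Res., 2004, 339--374.

\bibitem{benoistqi} Y. Benoist, Convexes hyperboliques et quasiisom\'etries, \emph{Geom. Dedicata} 122 (2006).

\bibitem{bh} Y. Benoist, D. Hulin, Cubic differentials and finite volume convex projective surfaces, \emph{Geom. Topol.} 17 (2013), 595--620.

\bibitem{benzecri} J.-P. Benz\'ecri, Sur les vari\'et\'es localement affines et localement projectives, \emph{Bull. Soc. Math. France} 88 (1960), 229--332.

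\bibitem{buser} P. Buser, A note on the isoperimetric constant, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 15 (1982), 213--230.

\bibitem{calabi} E. Calabi, Complete affine hyperspheres I, \emph{Symposia Mathematica} X (1972), 19--38.

\bibitem{crx} L. Chen, X. Rong, S. Xu, Quantitative volume space form rigidity under lower Ricci curvature bound I, \emph{J. Differential Geom.} 113 (2019); arXiv:1604.06986.

\bibitem{cy1} S.-Y. Cheng, S.-T. Yau, On the regularity of the Monge--Amp\`ere equation $\det(\partial^2u/\partial x_i\partial x_j)=F(x,u)$, \emph{Comm. Pure Appl. Math.} 30 (1977), 41--68.

\bibitem{cy2} S.-Y. Cheng, S.-T. Yau, Complete affine hypersurfaces I. The completeness of affine metrics, \emph{Comm. Pure Appl. Math.} 39 (1986), 839--866.

\bibitem{crampon} M. Crampon, Entropies of strictly convex projective manifolds, \emph{J. Mod. Dyn.} 3 (2009), 511--547; arXiv:0904.2489.

\bibitem{glm} T. Gelander, A. Levit, G. Margulis, Effective discreteness radius of stabilizers for stationary actions, \emph{Michigan Math. J.} 72 (2022).

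\bibitem{gromov} M. Gromov, Volume and bounded cohomology, \emph{Publ. Math. IH\'ES} 56 (1982), 5--99.

\bibitem{kapovich} M. Kapovich, Convex projective structures on Gromov--Thurston manifolds, \emph{Geom. Topol.} 11 (2007), 1777--1830.

\bibitem{km} D. Kazhdan, G. Margulis, A proof of Selberg's hypothesis, \emph{Mat. Sb.} 75 (1968), 163--168.

\bibitem{kz} D. M. Kim, A. Zimmer, Measurable boundary maps and Patterson--Sullivan measures for non-Borel Anosov groups on the Furstenberg boundary, arXiv:2603.28694.

\bibitem{labw} F. Labourie, R. Wentworth, Variations along the Fuchsian locus, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem{lw} F. Ledrappier, X. Wang, An integral formula for the volume entropy with applications to rigidity, \emph{J. Differential Geom.} 85 (2010).

\bibitem{loftin} J. Loftin, Survey on affine spheres, in \emph{Handbook of geometric analysis, No. 2}, International Press, 2010.

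\bibitem{nie} X. Nie, On the Hilbert geometry of simplicial Tits sets, \emph{Ann. Inst. Fourier} 65 (2015); arXiv:1111.1288.

\bibitem{ns} K. Nomizu, T. Sasaki, \emph{Affine differential geometry}, Cambridge University Press, 1994.

\bibitem{sullivan} D. Sullivan, Related aspects of positivity in Riemannian geometry, \emph{J. Differential Geom.} 25 (1987), 327--351.

\bibitem{tamburelli} A. Tamburelli, Positivity of simplicial volume of convex projective manifolds, arXiv:2611.20237.

\bibitem{tholozan} N. Tholozan, Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into $\mathrm{PSL}(3,\R)$, \emph{Duke Math. J.} 166 (2017); arXiv:1506.04640.

\bibitem{vw} C. Vernicos, C. Walsh, Flag-approximability of convex bodies and volume growth of Hilbert geometries, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem{zimmer} A. Zimmer, Projective Anosov representations, convex cocompact actions, and rigidity, \emph{J. Differential Geom.} 119 (2021); arXiv:1704.08582.

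\end{thebibliography}

\end{document}
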